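\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Mixing time of random reversals and other packet shuffles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A step of the random reversal chain on $n$ cards picks a uniform segment of the deck and reverses its order. Durrett placed the mixing time of this chain between $\frac12 n\log n$ and $2n\log n$. We prove that it has a cutoff at $\frac12 n\log n$, and we find the limit profile. The proof covers a general class of shuffles that cut the deck in $r$ random places and rearrange the packets, among them prefix reversals, block transpositions and Borel's shuffle. Each has a cutoff at $\frac1r n\log n$ with a Poisson profile.
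\end{abstract}
Key words: Markov chain, mixing time, cutoff, random reversals.

\section{Introduction}

Many natural ways of rearranging a list move long blocks of it at once. People shuffle cards in packets, and a chromosome evolves by inversions of whole segments. Such a move displaces a positive fraction of the items, but it separates only a few pairs of neighbors. With $r$ cuts per step, about $\frac1r n\log n$ steps pass before all the original neighbors have been separated. A basic question is whether the list is random as soon as this has happened.

The corresponding question for shuffles that move a few cards at a time is well understood. Diaconis and Shahshahani \cite{DS} proved that random transpositions mix at time $\frac12 n\log n$, which is when every card has been touched, and Teyssier \cite{T} found the limit profile. Berestycki and \c{S}eng\"ul \cite{BS} proved cutoff for walks generated by other conjugacy classes of small support. These arguments rely on invariance under conjugation, which block moves lack. For the overhand shuffle, where the number of cuts is of order $n$, cutoff is the subject of a recent preprint of Jiang \cite{J}.

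This paper concerns shuffles with a bounded number of cuts. An early example, from the book of Borel and Ch\'eron \cite{BC}, draws a random packet out of the deck and puts it on top. Diaconis and Saloff-Coste \cite{DSC} showed by comparison that order $n\log n$ such steps suffice. Durrett \cite{D} studied the {\it random reversal chain}, which reverses a uniform segment, as a model for gene order. He proved a lower bound of $\frac12n\log n$ by counting conserved neighbors, and an upper bound of $2n\log n$ by comparison. The spectral gap was computed by Chung and Tobin \cite{CT} for reversals and by Cesi \cite{Ce} for prefix reversals. As far as we know, neither cutoff nor the leading constant of the mixing time was known for any of these chains. We show that for all of them the answer to the question above is yes.

One step of our proof resembles a device of Morris, Ning and Peres \cite{MNP}. To study the Card-Cyclic-to-Random shuffle they put a barrier in a gap of the deck and let the shuffle carry it along. They followed the mean position of a single barrier and obtained a lower bound. We use $m$ barriers and obtain an upper bound. If the deck is cut only at barriers, then the pieces between the barriers perform the same shuffle on a smaller deck. This compares the shuffle with a chain that rearranges the pieces uniformly, and for large $m$ the comparison loses nothing to first order. Averaging over small subsystems is familiar from work on the Kac walk \cite{CCL,Ca}. We count the large eigenvalues of the second chain by the local-to-global method of \cite{KO,ALOV,AL}. The resulting $L^2$ bound matches a lower bound that comes from conserved neighbors, and this determines the profile.

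\section{Statement of main results}

Lay $n$ cards in a row. There are $n-1$ inner gaps and two outer gaps. Fix $r\ge1$. A {\it rule} is a signed permutation of $r+1$ packets. It lists the packets in their new order, with a minus sign for each packet that is reversed. Let $\nu$ be a probability measure on rules that does not depend on $n$. From now on we consider only rules in the support of $\nu$.

The left end of the deck is {\it fixed} if every rule leaves the first packet first and unreversed. Otherwise it is {\it free}. The same terms apply to the right end. The {\it eligible} gaps are the inner gaps together with the outer gap at each fixed end. A step of the {\it packet shuffle} cuts the deck at a uniform set of $r$ eligible gaps and applies an independent rule drawn from $\nu$. (The packet at a fixed end may be empty.) The $r$ gaps where the rearranged packets meet are the {\it junctions}.

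If no rule reverses a packet, the state space is $S_n$ and we call the shuffle {\it plain}. Otherwise there are two versions. In the {\it signed} shuffle, reversing a packet also turns over each of its cards, so there are $2^nn!$ states. In the {\it unsigned} shuffle we record only the order of the cards. We call $\nu$ {\it admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] Every rule has the same probability as its inverse.
\item[(A2)] No rule puts the two sides of a cut back together, or attaches the two ends of the deck to each other.
\item[(A3)] Each free end of the deck is sent to a junction by some rule.
\item[(A4)] For all large $n$ the plain or signed shuffle, whichever applies, is irreducible.
\end{itemize}
Each of the following rules, used with probability one, is admissible.
\begin{center}
\begin{tabular}{llc}
shuffle & rule & $r$\\ \hline
prefix reversal (pancake flipping) & $(-1,2)$ & 1\\
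random reversal & $(1,-2,3)$ & 2\\
Borel's shuffle & $(2,1,3)$ & 2\\
three-packet overhand shuffle & $(3,2,1)$ & 2\\
block transposition & $(1,3,2,4)$ & 3\\
block interchange & $(1,4,3,2,5)$ & 4
\end{tabular}
\end{center}

Let $P$ be the transition matrix. It is symmetric by (A1), so the uniform distribution $\U$ is stationary. The total variation distance
\[
d(t)=\|P^t(\sigma_0,\cdot)-\U\|_{\rm TV}=\tfrac12\sum_\sigma|P^t(\sigma_0,\sigma)-\U(\sigma)|
\]
is the same for every starting state $\sigma_0$. Let $t_{\rm mix}(\epsilon)$ be the least $t$ with $d(t)\le\epsilon$. Set
\[
a=1\ \text{ (plain)},\qquad a=\tfrac12\ \text{ (signed)},\qquad a=2\ \text{ (unsigned)},
\]
and write $\Poi(x)$ for the Poisson distribution with mean $x$.

\begin{theorem}\label{main}
For every admissible packet shuffle with $r$ cuts and every real $c$,
\[
\lim_{n\to\infty}d\Bigl(\Bigl\lfloor \frac nr(\log n+c)\Bigr\rfloor\Bigr)
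=\bigl\|\Poi(a+e^{-c})-\Poi(a)\bigr\|_{\rm TV}.
\]
In particular, $t_{\rm mix}(\epsilon)=\frac1rn\log n+O(n)$ for each fixed $\epsilon\in(0,1)$.
\end{theorem}

\begin{theorem}\label{gapthm}
The spectral gap of every admissible packet shuffle with $r$ cuts is $r/n+O(n^{-5/4})$.
\end{theorem}

\noindent{\bf Remark.} Some definitions of these chains let the deck stand still with probability $O(1/n)$, for instance by allowing the two cuts of a reversal to coincide. Since $d(t)$ is monotone and the profile is continuous, Theorem \ref{main} holds for these versions too.

\medskip\noindent{\bf Remark.} The proof uses both the symmetry (A1) and the uniformity of the cuts. It does not cover the $L$-reversal chain of \cite{D,M}, in which only short segments are reversed.

\medskip
Sections \ref{lower} and \ref{upper} contain the lower and upper estimates, and Theorem \ref{gapthm} is proved in Section \ref{secgap}. In Section \ref{profile} we combine the estimates to prove Theorem \ref{main}. Throughout, $C$ denotes a constant that depends only on $\nu$ and may change from line to line. Inner products and norms are taken with respect to probability measures, and $\|\cdot\|$ is the $L^2$ norm.

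\section{Lower bound}\label{lower}

\subsection{Conserved neighbors}

Give every card two {\it sides}, one facing each neighboring gap. A {\it join} is an unordered pair of sides, belonging to different cards, that can face each other. In the plain case a join consists of a right side and a left side. In the signed case it consists of any two sides of different cards. Moving or reversing a packet preserves the joins inside it.

In this section an {\it adjacency} means a join in the plain and signed cases, and an unordered pair of cards in the unsigned case. There are $M=n(n-1)/a$ possible adjacencies. Every state has $n-1$ of them, and under $\U$ each is present with probability $p=a/n$. Let $Y(\sigma,\sigma')$ be the number of adjacencies common to $\sigma$ and $\sigma'$, and write $Y=Y(\sigma_0,\cdot)$.

Fix $j$. Under $\U$, any $j$ given adjacencies of $\sigma_0$ are all present with probability at most $(1+o(1))p^j$. This is an asymptotic equality when they involve $2j$ different cards. Hence $\E_\U\binom Yj\to a^j/j!$, and so
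\begin{equation}\label{poisson}
\text{under $\U$, the variable $Y$ converges to $\Poi(a)$ in law and with all moments.}
\end{equation}

\subsection{The test functions}

Define the Charlier polynomials $G_j$ by
\begin{equation}\label{charlier}
\sum_{j\ge0}z^jG_j(y)=(1+z)^ye^{-az}.
\end{equation}
The leading term of $G_j$ is $y^j/j!$. Under $\Poi(a)$, the product of the generating functions at $z$ and at $w$ has mean $e^{azw}$. So the $G_j$ are orthogonal under $\Poi(a)$, with squared norms $a^j/j!$.

We need versions of these polynomials that are positive semidefinite as kernels. Let $\one_e$ indicate that the adjacency $e$ is present. For an arbitrary set $S$ of possible adjacencies put $f_S=\prod_{e\in S}(\one_e-p)$. If $Y(\sigma,\sigma')=y$, then
\[
\sum_Sz^{|S|}f_S(\sigma)f_S(\sigma')=
\bigl(1+z(1-p)^2\bigr)^y\bigl(1-zp(1-p)\bigr)^{2(n-1-y)}\bigl(1+zp^2\bigr)^{M-2(n-1)+y}.
\]
The right side has the form $A_n(z)^yB_n(z)$, where $A_n(0)=1$, and where $A_n(z)\to1+z$ and $B_n(z)\to e^{-az}$ coefficient by coefficient. Therefore
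\begin{equation}\label{kernel}
\sum_{|S|=j}f_S(\sigma)f_S(\sigma')=F_j\bigl(Y(\sigma,\sigma')\bigr)
\end{equation}
for a polynomial $F_j$ of degree at most $j$, whose coefficients converge to those of $G_j$ as $n\to\infty$.

Let $h_t$ be the density of $P^t(\sigma_0,\cdot)$ with respect to $\U$. For $0<b<1$, let $\Pi_b$ be the orthogonal projection onto the span of the eigenfunctions of $P$ with eigenvalue greater than $1-b$.

\begin{lemma}\label{lowerlemma}
Fix $b\in(0,1)$, a real $c$ and an integer $j\ge0$. If $t=\frac nr(\log n+c)+O(1)$, then
\[
\liminf_{n\to\infty}\ \ip{\Pi_bh_t}{F_j(Y)}\ge e^{-cj}/j!\,.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the sum, over all $S$ with $|S|=j$, of the spectral measures of $f_S$ for $P$. By (\ref{kernel}) its total mass is $F_j(n-1)=(1+o(1))n^j/j!$. Its first moment is $\E F_j(Y(\sigma,\sigma'))$, where $(\sigma,\sigma')$ is one step of the stationary chain. A step destroys at most $r$ adjacencies, so
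\begin{equation}\label{mean}
\frac1{F_j(n-1)}\int\beta\,d\mu(\beta)\ge1-\frac{rj}n-O(n^{-2}).
\end{equation}
The inner product in the lemma equals $\sum_{|S|=j}f_S(\sigma_0)\,(\Pi_bP^tf_S)(\sigma_0)$. It does not depend on $\sigma_0$, because renaming the cards and their sides acts transitively on states, commutes with $P$ and preserves $Y(\cdot,\cdot)$. Averaging over $\sigma_0$ and applying Jensen's inequality to $\max(\beta,0)^t$, we get
\[
\ip{\Pi_bh_t}{F_j(Y)}=\int_{\beta>1-b}\beta^t\,d\mu(\beta)
\ge F_j(n-1)\Bigl[\Bigl(1-\frac{rj}n-O(n^{-2})\Bigr)^t-(1-b)^t\Bigr].
\]
The right side converges to $e^{-cj}/j!$.
\end{proof}

\section{Upper bound}\label{upper}

In Sections \ref{secbar} to \ref{secstart} the shuffle is plain or signed, and $\Omega$ is its state space. The unsigned shuffle will be treated as a quotient of the signed one.

\subsection{The barriers}\label{secbar}

Close the row into a circle by adding one more card, the {\it joker}, between its two ends. There are now $K=n+1$ cards and $K$ gaps. We identify a state with its set of $K$ joins, which include two joins to the joker. Thus $\Omega$ consists of all the ways of linking the $K$ cards into a single circle. A side of the joker is called free if it faces a free end of the deck. A join lies in an eligible gap exactly when it contains no free side of the joker, and then we call the join eligible.

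Let $N\in\{n-1,n,n+1\}$ be the number of eligible gaps. It is convenient to index the shuffles by this number. Write $\gamma(N)$ for the spectral gap, which is one minus the second largest eigenvalue, and $\beta_{\min}(N)$ for the least eigenvalue.

Let $\sigma$ be uniform on $\Omega$, and list its joins in a uniform random order. Let $J_i$ be the set of the first $i$ joins. Define a symmetric Markov operator $Q_m$ by
\[
\ip f{(I-Q_m)f}=\E\Var\bigl(f(\sigma)\mid J_{K-m}\bigr).
\]
In words, $Q_m$ opens $m$ random gaps of the circle and relinks the pieces uniformly.

\begin{lemma}\label{barrier}
If $r+2\le m\le N$, then $I-P\ge\gamma(m)(I-Q_m)$ and $P\ge\beta_{\min}(m)I$ as quadratic forms.
\end{lemma}

\begin{proof}
Put barriers in $m$ of the eligible gaps, and consider the following auxiliary chain on decks with barriers. Cut at $r$ barriers chosen uniformly, apply a rule drawn from $\nu$, and put those $r$ barriers in the junctions. The other barriers travel with their packets. Here is a step for Borel's shuffle with $m=4$, in which the first and third barriers are chosen.
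\[
\begin{array}{c}
1\ \ 2\ \mid\ 3\ \mid\ 4\ \ 5\ \ 6\ \mid\ 7\ \mid\ 8\ \ 9\\[2pt]
3\ \mid\ 4\ \ 5\ \ 6\ \mid\ 1\ \ 2\ \mid\ 7\ \mid\ 8\ \ 9
\end{array}
\]
The set $J'$ of eligible joins that carry no barrier never changes. Given $J'$, the piece at a fixed end stays where it is. The other pieces are nonempty, and the states with this $J'$ correspond to the plain or signed arrangements of these pieces. Regard each of them as one card. Then on the states with a given $J'$, the auxiliary chain is exactly the packet shuffle with $m$ eligible gaps.

Start from a uniform deck $\sigma$ with a uniform set of barriers, and let $\sigma'$ be the deck after one auxiliary step. The cuts form a uniform set of $r$ eligible gaps, so $(\sigma,\sigma')$ is a stationary step of $P$. Conditioning on $J'$ gives $\E f(\sigma)f(\sigma')\ge\beta_{\min}(m)\|f\|^2$, and also
\[
\ip f{(I-P)f}=\tfrac12\E\bigl(f(\sigma)-f(\sigma')\bigr)^2\ge\gamma(m)\,\E\Var(f\mid J').
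\]
Finally, $J_{K-m}$ contains at least $N-m$ eligible joins. If we choose $N-m$ of them uniformly, we obtain a set that has the same joint law with $\sigma$ as $J'$ has. Hence $\E\Var(f\mid J')\ge\E\Var(f\mid J_{K-m})$.
\end{proof}

As a first consequence, there is a constant $b_0>0$ such that
\begin{equation}\label{negative}
\beta_{\min}(N)\ge-1+b_0\qquad\text{for all large }N.
\end{equation}
By the lemma, it is enough to find one large deck on which the shuffle is irreducible and aperiodic. An irreducible symmetric walk on a group is periodic only if some homomorphism to $\{\pm1\}$ sends every move to $-1$. Here these homomorphisms are generated by the sign of the permutation and the parity of the number of cards turned over. If the deck size is a large multiple of $4$, there is a move whose packet sizes are all multiples of $4$, and both homomorphisms send it to $1$.

\subsection{Eigenvalue estimates}

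Given $J_i$, the state $\sigma$ is a uniform circle made of $K-i$ pieces, each with two open sides. The next lemma says that two random joins of such a circle have very little positive correlation. Put
\[
\eta_k=\frac2{(k-1)(k-2)},\qquad\text{so that}\qquad\sum_{l\ge k+2}\eta_l=\frac2k.
\]

\begin{lemma}\label{local}
Let $\sigma$ be a uniform circle of $k\ge4$ cards, and let $e_1,e_2$ be two distinct joins of $\sigma$ chosen uniformly. Let $w$ be a real function on the possible joins with $\sum_ew(e)=0$. Then
\begin{equation}\label{corr}
\E\,w(e_1)w(e_2)\le\eta_k\,\E\,w(e_1)^2.
\end{equation}
If moreover $\sum_{e\ni x}w(e)=0$ for every side $x$, then $\E\,w(e_1)w(e_2)\ge0$.
\end{lemma}

\begin{proof}
Let $\theta=1$ in the plain case and $\theta=2$ in the signed case. For a join $e$, let $\bar e$ be the join formed by the other sides of the same two cards. Two distinct joins $e,e'$ can occur together unless they share a side or $e'=\bar e$. The join $e_1$ is uniform. Given $e_1$, the join $e_2$ is uniform among the $\theta(k-1)(k-2)$ joins that can occur with it. Since $\sum_e w(e)=0$, the sum of $w(e)w(e')$ over the ordered pairs that can occur together is
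\[
\sum_ew(e)^2-\sum_ew(e)w(\bar e)-\sum_x\Bigl(\sum_{e\ni x}w(e)\Bigr)^2.
\]
The first two terms together lie between $0$ and $2\sum_ew(e)^2$. Both claims follow.
\end{proof}

Let $\Gamma$ be the group of renamings of all $K$ cards, the joker included. In the signed case a renaming may also exchange the two sides of any card. Let $X_i$ be the set of values of $J_i$, equipped with the law of $J_i$. The group $\Gamma$ acts on $\Omega$ and on each $X_i$, and it commutes with $Q_m$. Let $R$ be a self-adjoint idempotent in the group algebra of $\Gamma$, for example the identity or the average over a subgroup. Put $d_j=\dim RL^2(X_j)$.

\begin{lemma}\label{count}
Let $m\ge5$ and $1\le j\le K-m$. On $RL^2(\Omega)$, the operator $I-Q_m$ has at most $d_{j-1}$ eigenvalues, counted with multiplicity, that are smaller than
\[
\frac{mj}K\Bigl(1-\frac{C\log m}m-\frac{mj}K\Bigr).
\]
\end{lemma}

\begin{proof}
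The first part of the proof is the induction of \cite{KO,ALOV,AL}. The second part is the variance form of that method, as in \cite{CLV,GM}.

Let $D_i:L^2(X_i)\to L^2(X_{i-1})$ be conditional expectation given $J_{i-1}$, and let $L_i=I-D_i^*D_i$. These maps commute with $R$, and we restrict them to its range. We have $\ip g{L_ig}=\E\Var(g(J_i)\mid J_{i-1})$. Let $e_1,e_2$ be the two joins listed just after $J_{i-1}$. Given $J_{i+1}$, the set $J_i$ is obtained by deleting a uniform element. So for $i\le K-3$,
\begin{align*}
\ip g{(I-D_{i+1}D_{i+1}^*)g}&=\E\Var(g(J_i)\mid J_{i+1})\\
&=\frac i{i+1}\cdot\frac12\,\E\bigl(g(J_{i-1}\cup\{e_1\})-g(J_{i-1}\cup\{e_2\})\bigr)^2\\
&\ge\frac i{i+1}(1-\eta_{K-i+1})\ip g{L_ig},
\end{align*}
where we used (\ref{corr}) conditionally on $J_{i-1}$. The operators $I-D_{i+1}D_{i+1}^*$ and $L_{i+1}$ have the same eigenvalues below $1$, with the same multiplicities. Also $L_j$ has at most $d_{j-1}$ eigenvalues below $1$, because $D_j$ has rank at most $d_{j-1}$. By induction and the min-max principle, all but at most $d_{j-1}$ eigenvalues of $L_{K-m}$ are at least
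\begin{equation}\label{level}
\frac j{K-m}\prod_{l\ge m+2}(1-\eta_l)\ \ge\ \frac jK\Bigl(1-\frac2m\Bigr).
\end{equation}

Now let $f\in RL^2(\Omega)$. Consider the martingale $f_i=\E(f\mid J_i)$, and put
\[
\Delta_i=\E(f_i-f_{i-1})^2=\ip{f_i}{L_if_i}.
\]
Condition on $J_{i-1}$, where $i\le K-3$, and write $\eta=\eta_{K-i+1}$. Then $\Phi=f_{i+1}-f_{i-1}$ is a symmetric function of $e_1,e_2$, and $w(e_1)=\E(\Phi\mid e_1)$ equals $f_i-f_{i-1}$. By Cauchy--Schwarz and (\ref{corr}),
\[
2\|w\|^2=\ip\Phi{w(e_1)+w(e_2)}\le\|\Phi\|\sqrt{2(1+\eta)}\,\|w\|.
\]
Thus $\|\Phi\|^2-\|w\|^2\ge(1-2\eta)\|w\|^2$. Averaging over $J_{i-1}$ gives $\Delta_{i+1}\ge(1-2\eta_{K-i+1})\Delta_i$. It follows that $\Delta_{K-k}\ge(1-4/k)\Delta_{K-m}$ for $4\le k<m$, and hence
\[
\ip f{(I-Q_m)f}=\|f\|^2-\|f_{K-m}\|^2=\sum_{k=0}^{m-1}\Delta_{K-k}\ge(m-C\log m)\Delta_{K-m}.
\]
By (\ref{level}), there is a subspace of codimension at most $d_{j-1}$ on which the left side is at least $x\|f_{K-m}\|^2$, where $x=\frac jK\max(m-C\log m,0)$. On this subspace
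\[
\ip f{(I-Q_m)f}\ge\frac x{1+x}\|f\|^2\ge(x-x^2)\|f\|^2,
\]
which proves the lemma.
\end{proof}

\subsection{The spectral gap}\label{secgap}

To use Lemma \ref{barrier} without losing a constant factor, we need to know that $m\gamma(m)$ is asymptotically at least $r$. We deduce this from Lemma \ref{barrier} itself. We will see that an eigenfunction which decays too slowly must be nearly orthogonal to the space
\[
V=\Bigl\{f=\sum_ew(e)\one_e:\ \E_\U f=0\Bigr\},
\]
where $e$ ranges over the possible joins of the $K$ cards. For such functions the comparison improves by a factor close to $2$. Let $\Pi_V$ be the orthogonal projection onto $V$.

\begin{lemma}\label{double}
If $m$ is large enough, then for all sufficiently large $n$ the following holds. Every $\psi$ with mean zero, $\|\psi\|=1$ and $\|\Pi_V\psi\|\le0.1$ satisfies $\ip\psi{(I-Q_m)\psi}\ge1.9\,m/K$.
\end{lemma}

\begin{proof}
For a side $x$, let $u_x(e)$ indicate that $x\in e$, and let $E\subset L^2(X_1)$ be the span of the $u_x$. Each side lies in exactly one join of $\sigma$, so coefficients $w\in E$ give constant functions $\sum_ew(e)\one_e$. If $w\in E^\perp$, then $f=\sum_ew(e)\one_e$ has mean zero, and the last claim of Lemma \ref{local} gives $\|f\|^2\ge K\,\E w(e_1)^2$. Thus $w\mapsto f$ is a bijection from $E^\perp$ to $V$. Given $J_{K-m}$, only the last $m$ joins contribute to the variance of $f$. So by (\ref{corr}),
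\begin{equation}\label{onV}
\ip f{(I-Q_m)f}\le m(1+m\eta_K)\,\E w(e_1)^2\le\frac mK(1+m\eta_K)\|f\|^2\qquad(f\in V).
\end{equation}

Let $R$ be the central projection onto the irreducible representations of $\Gamma$ that occur in $L^2(\Omega)$. Every irreducible constituent of $E$ contains a nonzero vector fixed by the stabilizer of some side $x$, namely the projection of $u_x$. This stabilizer acts transitively on $\Omega$. So the only constituent of $E$ that occurs in $L^2(\Omega)$ is the trivial one. Since $\Gamma$ is transitive on joins, $RE$ consists of constants. Hence $d_0=1$ and $d_1\le1+\dim V$.

Let $\epsilon=0.01$, and consider $q=\frac Km(I-Q_m)$ on functions with mean zero. Take $m$ large and then $n$ large. By Lemma \ref{count} with $j=1$, we have $q\ge1-\epsilon$. By the same lemma with $j=2$, the span $W$ of the eigenfunctions of $q$ with eigenvalue below $2-\epsilon$ satisfies $\dim W\le\dim V$. For every unit vector $f$ with mean zero,
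\begin{equation}\label{qbound}
\ip f{qf}\ge2-\epsilon-\|\Pi_Wf\|^2.
\end{equation}
If $f\in V$, the left side is at most $1+\epsilon$ by (\ref{onV}), and so $\|f-\Pi_Wf\|^2\le2\epsilon$. It follows that $\dim W=\dim V$ and $\|\Pi_V-\Pi_W\|\le\sqrt{2\epsilon}$. Now (\ref{qbound}) gives $\ip\psi{q\psi}\ge2-\epsilon-(0.1+\sqrt{2\epsilon})^2>1.9$.
\end{proof}

\begin{lemma}\label{spread}
Suppose that $N$ is large and $N\gamma(N)<r-N^{-1/4}$. Then $P$ has an eigenfunction $\psi$ with eigenvalue $1-\gamma(N)$, mean zero and norm one, such that $\|\Pi_V\psi\|\le CN^{-1/4}$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(N)$, and let $\psi$ be any eigenfunction with eigenvalue $1-\gamma$, mean zero and norm one. We first show that $\psi$ has little mass on the states that contain a given join. Since $P$ is symmetric, Schur's test gives
\begin{equation}\label{schur}
\|\one_AP\one_B\|^2\le\max_{\sigma\in A}P(\sigma,B)\cdot\max_{\sigma\in B}P(\sigma,A)\qquad(A,B\subset\Omega),
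\end{equation}
where the indicators act by multiplication. Suppose that from every state of $A$ the chain leaves $A$ with probability at least $\kappa$. Then $\|\one_AP\one_A\|\le1-\kappa$, and the eigenvalue equation yields
\begin{equation}\label{escape}
(\kappa-\gamma)\|\one_A\psi\|\le\|\one_AP\one_{A^c}\psi\|.
\end{equation}

For a side $x$, let $B_x$ be the set of states in which $x$ is joined to a free side of the joker. By (A3), the chain leaves $B_x$ with probability bounded below by a positive constant. It can enter $B_x$ only if the gap at $x$ is cut, which has probability at most $r/N$. Hence (\ref{schur}) and (\ref{escape}) give
\begin{equation}\label{Bx}
\|\one_{B_x}\psi\|\le CN^{-1/2}.
\end{equation}

For a join $e=\{x,y\}$, let $A_e$ be the set of states containing $e$. Suppose that $e$ is eligible. By (A2), the chain leaves $A_e$ with probability $r/N$. From a state outside $A_e\cup B_x\cup B_y$, it can enter $A_e$ only if two specified gaps are cut, which has probability at most $C/N^2$. From a state in $B_x\cup B_y$ it enters with probability at most $r/N$, since by (A2) at least one of $x,y$ must come from a cut. Therefore
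\[
N^{-5/4}\|\one_{A_e}\psi\|\le\Bigl(\frac rN-\gamma\Bigr)\|\one_{A_e}\psi\|
\le CN^{-3/2}+\frac rN\|\one_{B_x\cup B_y}\psi\|\le CN^{-3/2}.
\]
If $e$ is not eligible, then $A_e\subset B_x\cup B_y$ and (\ref{Bx}) applies. So for every join $e$,
\begin{equation}\label{Ae}
\|\one_{A_e}\psi\|\le CN^{-1/4}.
\end{equation}

It remains to choose $\psi$ well. If $\psi\perp V$ we are done. Otherwise $\ip\psi{\one_e}\ne0$ for some $e$. Mark three cards, including the joker and the two cards of $e$. Let $\Gamma'\subset\Gamma$ be the subgroup that fixes the six marked sides. It commutes with $P$ and fixes $\one_e$. After averaging over $\Gamma'$ and normalizing, we may thus assume that $\psi$ is $\Gamma'$-invariant.

Then $v=\Pi_V\psi$ is $\Gamma'$-invariant, and so it can be written with $\Gamma'$-invariant coefficients $w$. These take one value on all joins between unmarked cards. For each marked side $x$, they also take one value on all joins from $x$ to an unmarked card. Consequently $v$ equals a constant $v_0$ outside the set $A$ of states in which two marked cards are neighbors. Since $\U(A)=O(1/N)$, we have $|v_0|\le2\|v\|$. As $\psi$ has mean zero,
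\[
\|v\|^2=\ip\psi{v-v_0}=\ip{\one_A\psi}{v-v_0}\le3\|v\|\,\|\one_A\psi\|.
\]
The set $A$ is a union of at most twelve sets $A_e$, so (\ref{Ae}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gapthm}]
Put $\kappa_N=N\gamma(N)$ and $\kappa=\min(r,\liminf_N\kappa_N)$. Apply Lemmas \ref{barrier} and \ref{count} with $j=1$ and one large fixed $m$. Since $\gamma(m)>0$ by (A4), we get $\kappa>0$.

Now fix $m$ so large that Lemma \ref{double} applies and $\kappa_m\ge0.9\kappa$. Suppose that $N$ is large and $\kappa_N<r-N^{-1/4}$. With $\psi$ from Lemma \ref{spread}, Lemmas \ref{barrier} and \ref{double} give
\[
\gamma(N)=\ip\psi{(I-P)\psi}\ge1.9\,\gamma(m)\,m/K,
\]
and hence $\kappa_N\ge1.5\kappa$. So for all large $N$ we have $\kappa_N\ge\min(r-N^{-1/4},\,1.5\kappa)$. Taking the lower limit forces $\kappa=r$. The same inequality then reads
\begin{equation}\label{gap}
N\gamma(N)\ge r-N^{-1/4}\qquad\text{for all large }N.
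\end{equation}
The gap of the unsigned shuffle is at least that of the signed shuffle. In all three cases the functions $\one_e-p$ of Section \ref{lower} have mean zero, so (\ref{mean}) with $j=1$ shows that the gap is at most $r/n+O(n^{-2})$.
\end{proof}

\subsection{The first $O(n)$ steps}\label{secstart}

The estimates so far are sharp only for eigenvalues near $1$. The following crude bound will take care of the others.

\begin{lemma}\label{startup}
For every $\alpha>0$ there is an integer $L$ such that, for large $n$, we can write $h_{Ln}=h'+h''$ with $0\le h'\le n^{\alpha n}$, $h''\ge0$ and $\|h''\|_1=o(1)$.
\end{lemma}

\begin{proof}
A state is a perfect matching of the $2K$ sides. The union of the matchings $\sigma_0$ and $\sigma$ splits into alternating cycles, as in the breakpoint graph of Bafna and Pevzner \cite{BP}. Let $Z(\sigma)$ be the number of these cycles, where a join common to both matchings counts as a cycle. We bound $h_u(\sigma)$ in terms of $Z(\sigma)$, and then show that $Z$ is usually small.

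Define a chain $\widetilde P$ on all perfect matchings of the sides. It opens the pairs that contain a free side of the joker and $r$ other pairs chosen uniformly, and it rematches the opened sides uniformly. On $\Omega$ we have $P\le(2r+4)!\,\widetilde P$ entry by entry. The measure $\widetilde P^u(\sigma_0,\cdot)$ is invariant under the group of all permutations of the sides that preserve $\sigma_0$ and fix both sides of the joker. This group has at least $(n-1)!$ elements. An element that also preserves $\sigma$ is determined by the image of one side from each alternating cycle. So the orbit of $\sigma$ has at least $(n-1)!/(2K)^{Z(\sigma)}$ elements. Since $|\Omega|\le2^nn!$, we obtain
\begin{equation}\label{atom}
h_u(\sigma)\le2^nn\,C^u(2K)^{Z(\sigma)}.
\end{equation}

Measure the length of an alternating path or cycle by the number of its pairs from $\sigma_0$. Fix an integer $\ell>8/\alpha$. Call a cycle {\it short} if its length is less than $\ell$ and it contains no free side of the joker. Let $\sigma_t$ be the state at time $t$, and let $W_t$ be the sum of $\ell-\text{length}$ over its short cycles. Then
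\[
W_0\le\ell K,\qquad|W_{t+1}-W_t|\le r\ell,\qquad Z(\sigma_t)\le2+K/\ell+W_t.
\]

Think of a step as opening the joins at the cuts and at the free ends, and then linking the resulting paths into new cycles. Call the step {\it clean} if every path of length less than $\ell$ that starts at a side of a cut ends at the other side of the same cut. Such a path is a whole short cycle, opened in one place. If the step is not clean, then some cut lies within distance $\ell$, along its cycle, of another opened join. Given the past, this has probability at most $C\ell/N$.

Consider a new short cycle formed in a clean step. It contains a junction, and by (A2) one side of that junction comes from a cut. So the new cycle contains a path that was a whole short cycle. By (A2) again, the ends of this path are not joined to each other, so the new cycle is strictly longer than the old one. Hence a clean step never increases $W$, and it decreases $W$ by at least $1$ if it cuts a short cycle. There are at least $W_t/\ell$ short cycles, and each has an eligible join. Therefore
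\[
W_{t+1}\le\Bigl(1-\frac1{\ell N}\Bigr)W_t+\frac{C\ell^2}N+\xi_{t+1},
\]
where the $\xi_t$ are martingale differences bounded by $2r\ell$.

Iterate this inequality up to time $u=Ln$. The weighted sum of the $\xi_t$ has variance $O(n)$, so with probability $1-o(1)$,
\[
W_u\le\ell Ke^{-u/(\ell N)}+C\ell^3+n^{2/3}.
\]
If $L$ is a large enough constant, it follows that $Z(\sigma_u)\le\alpha n/2$ with probability $1-o(1)$. Take $h'=h_u\one_{\{Z\le\alpha n/2\}}$ and apply (\ref{atom}).
\end{proof}

\subsection{Proof of the upper bound}

We now allow all three kinds of shuffle. In the unsigned case, let $H\subset\Gamma$ be the subgroup generated by exchanging the two sides of a card other than the joker. The unsigned shuffle is the restriction of the signed operator $P$ to $H$-invariant functions. So (\ref{negative}) holds for it, and averaging $h'$ and $h''$ over $H$ shows that Lemma \ref{startup} does too. In the other two cases let $H$ be trivial.

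\begin{lemma}\label{upperlemma}
There is a constant $b\in(0,1)$ such that, if $c$ is fixed and $t=\frac nr(\log n+c)+O(1)$, then
\[
\limsup_{n\to\infty}\|\Pi_bh_t\|^2\le\exp(e^{-2c}/a)\qquad\text{and}\qquad\|h_t-\Pi_bh_t\|_1\to0.
\]
\end{lemma}

\begin{proof}
Let $R$ be the average over $H$, so that $d_j$ is the number of $H$-orbits in $X_j$. For $j\le n/2$ we have
\begin{equation}\label{dj}
d_j\le\frac1{j!}\Bigl(\frac{(n+2)^2}a\Bigr)^j.
\end{equation}
In the plain and signed cases this holds because there are $K(K-1)/a$ possible joins. In the unsigned case, an orbit is determined by a simple graph with $j$ edges whose vertices are the $n$ cards and the two sides of the joker.

Let $\delta>0$ be a small constant. For $1\le j\le\delta n$, apply Lemmas \ref{barrier} and \ref{count} with $m=\lceil\sqrt{n/j}\,\rceil$, and bound $\gamma(m)$ by (\ref{gap}). We find that $I-P$ has at most $d_{j-1}$ eigenvalues smaller than
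\[
\rho_j=\frac{rj}n\Bigl(1-C_1(j/n)^{1/8}\Bigr),
\]
where $C_1$ does not depend on $\delta$. Decrease $\delta$ so that $C_1\delta^{1/8}\le1/10$. Fix $b\in(0,1)$ with $b\le\min(b_0,r\delta/2)$. For large $n$ we have $b\le\rho_{\lfloor\delta n\rfloor}$.

List the eigenvalues of $P$ as $1=\beta_1\ge\beta_2\ge\cdots$. If $\beta_i>1-b$, then $i\le d_j$ for some $j\le\delta n$. For the least such $j$ we have $0<\beta_i\le1-\rho_j$, where $\rho_0=0$. The norm $\|\Pi_bh_t\|$ does not depend on $\sigma_0$, and averaging its square over $\sigma_0$ gives a trace. So by (\ref{dj}),
\begin{equation}\label{trace}
\|\Pi_bh_t\|^2=\sum_{\beta_i>1-b}\beta_i^{2t}\le\sum_{j\le\delta n}d_je^{-2t\rho_j}
\le\sum_{j\le\delta n}\frac1{j!}\Bigl[(1+o(1))\frac{e^{-2c}}a\,(ne^c)^{2C_1(j/n)^{1/8}}\Bigr]^j,
\end{equation}
where the $o(1)$ is uniform in $j$. For $j\le\sqrt n$ the bracket converges uniformly to $e^{-2c}/a$. For $\sqrt n<j\le\delta n$ the bracket is $O(n^{1/5})$ while $j!\ge(\sqrt n/e)^j$, so these terms sum to $o(1)$. This proves the first claim.

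For the second claim, apply Lemma \ref{startup} with $\alpha=b/(2r)$, and put $t'=t-Ln$. Then
\[
h_t-\Pi_bh_t=(I-\Pi_b)P^{t'}h'+P^{t'}h''-\Pi_bP^{t'}h''.
\]
By (\ref{negative}), the first term has $L^2$ norm at most $(1-b)^{t'}n^{\alpha n}$, which tends to $0$. The second has $L^1$ norm $\|h''\|_1=o(1)$. For the third, write $h''$ as a nonnegative combination of the densities of point masses. This gives
\[
\|\Pi_bP^{t'}h''\|\le\|h''\|_1\,\|\Pi_bh_{t'}\|.
\]
The last factor is bounded, by the first claim with $c-rL$ in place of $c$.
\end{proof}

\section{The limit profile}\label{profile}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t=\lfloor\frac nr(\log n+c)\rfloor$ and $s=e^{-c}$, and take $b$ from Lemma \ref{upperlemma}. For a fixed integer $k$ put
\[
g_k=\sum_{j=0}^k(s/a)^jF_j(Y),\qquad T_k=\sum_{j=0}^k\frac{(s^2/a)^j}{j!}.
\]
By (\ref{poisson}) and the orthogonality of the $G_j$, we have $\|g_k\|^2\to T_k$. Lemma \ref{lowerlemma} gives $\liminf\ip{\Pi_bh_t}{g_k}\ge T_k$. Together with the first claim of Lemma \ref{upperlemma}, this yields
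\[
\limsup_{n\to\infty}\|\Pi_bh_t-g_k\|^2\le e^{s^2/a}-T_k.
\]
By the second claim of that lemma,
\begin{equation}\label{approx}
\limsup_{n\to\infty}\|h_t-g_k\|_1\le\bigl(e^{s^2/a}-T_k\bigr)^{1/2},
\end{equation}
and the right side tends to $0$ as $k\to\infty$.

Let $\zeta$ have law $\Poi(a)$. By (\ref{poisson}),
\[
\lim_{n\to\infty}\|g_k-1\|_1=\E\Bigl|\sum_{j=0}^k(s/a)^jG_j(\zeta)-1\Bigr|.
\]
As $k\to\infty$ the sum converges in $L^2$, by orthogonality. By (\ref{charlier}) its limit is $(1+s/a)^\zeta e^{-s}$, which is the density of $\Poi(a+s)$ with respect to $\Poi(a)$. Since $d(t)=\frac12\|h_t-1\|_1$, we conclude from (\ref{approx}) that
\[
d(t)\to\|\Poi(a+s)-\Poi(a)\|_{\rm TV}.
\]
This limit tends to $1$ as $c\to-\infty$ and to $0$ as $c\to\infty$, which gives the statement about $t_{\rm mix}(\epsilon)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} V. L. Alev and L. C. Lau. Improved analysis of higher order random walks and applications. {\it Proc. STOC}, 2020.
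\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant. Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid. {\it Proc. STOC}, 2019.
\bibitem{BP} V. Bafna and P. Pevzner. Genome rearrangements and sorting by reversals. {\it SIAM J. Comput.} 25 (1996).
\bibitem{BS} N. Berestycki and B. \c{S}eng\"ul. Cutoff for conjugacy-invariant random walks on the permutation group. {\it Probab. Theory Related Fields} 173 (2019).
\bibitem{BC} \'E. Borel and A. Ch\'eron. {\it Th\'eorie math\'ematique du bridge \`a la port\'ee de tous}. Gauthier-Villars, 1940.
\bibitem{Ca} P. Caputo. On the spectral gap of the Kac walk and other binary collision processes. {\it ALEA} 4 (2008).
\bibitem{CCL} E. Carlen, M. C. Carvalho and M. Loss. Determination of the spectral gap for Kac's master equation and related stochastic evolution. {\it Acta Math.} 191 (2003).
\bibitem{Ce} F. Cesi. Cayley graphs on the symmetric group generated by initial reversals have unit spectral gap. {\it Electron. J. Combin.} 16 (2009).
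\bibitem{CLV} Z. Chen, K. Liu and E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. {\it Proc. STOC}, 2021.
\bibitem{CT} F. Chung and J. Tobin. The spectral gap of graphs arising from substring reversals. {\it Electron. J. Combin.} 24 (2017).
\bibitem{DSC} P. Diaconis and L. Saloff-Coste. Comparison techniques for random walk on finite groups. {\it Ann. Probab.} 21 (1993).
\bibitem{DS} P. Diaconis and M. Shahshahani. Generating a random permutation with random transpositions. {\it Z. Wahrsch. Verw. Gebiete} 57 (1981).
\bibitem{D} R. Durrett. Shuffling chromosomes. {\it J. Theoret. Probab.} 16 (2003).
\bibitem{GM} H. Guo and G. Mousa. Local-to-global contraction in simplicial complexes. Preprint, 2020.
\bibitem{J} Y. Jiang. Cutoff for the overhand shuffle. arXiv:2610.00137, 2026.
\bibitem{M} B. Morris. Improved mixing time bounds for the Thorp shuffle and $L$-reversal chain. {\it Ann. Probab.} 37 (2009).
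\bibitem{MNP} B. Morris, W. Ning and Y. Peres. Mixing time of the Card-Cyclic-to-Random shuffle. arXiv:1207.3406, 2012.
\bibitem{KO} T. Kaufman and I. Oppenheim. High order random walks: beyond spectral gap. {\it Combinatorica} 40 (2020).
\bibitem{T} L. Teyssier. Limit profile for random transpositions. {\it Ann. Probab.} 48 (2020).
\end{thebibliography}

\end{document}
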